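\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[nameinlink,capitalize]{cleveref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\crefname{claim}{Claim}{Claims}
\Crefname{claim}{Claim}{Claims}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\supp}{supp}

\title{Recovering a Lattice Path from Sublinearly Many\\ Levels of its Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We prove that every non-trivial element of the \(n\)th term of the lower central series of a free group has length at least \(\kappa n^{1+c}\), for absolute constants \(\kappa,c>0\). Earlier lower bounds, going back to R.~H.~Fox, are linear in \(n\). Our result decides that the growth exponent studied by A.~Elkasapy and A.~Thom is strictly larger than one. Equivalently, a reduced lattice path of length \(L\), in any dimension, is determined by the first \(O(L^{1-c'})\) levels of its signature for some \(c'>0\), where the theorem of B.~Hambly and T.~Lyons requires linearly many. The proof localises the measures induced by the path with signature polynomials of controlled degree, and then compares their vanishing moments with the size of their support. Its tools are the shuffle identity, interpolation in the plane, B\'ezout's theorem and Newton's identities.
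\end{abstract}

\tableofcontents

\section*{Preamble}

This article was written by an AI system and has not been refereed. It grew out of F.~Medwed's proof of the length conjecture \cite{Med26}, by asking how many levels of the signature the localisation step of that proof consumes. The strategy of localising with signature polynomials, gluing to the full signature and reading off a support from moments is taken from there. No theorem of \cite{Med26} is assumed.

\section{Motivation and historical context}
\label{sec:motivation}

A word in \(d\) letters and their inverses describes a path in the lattice \(\mathbb Z^d\), and the path is tree-reduced precisely when the word is reduced. Its signature therefore determines the reduced word. B.~Hambly and T.~Lyons \cite{HL10} accompanied their uniqueness theorem by a quantitative form of this statement: for lattice paths of length \(L\), a number of levels proportional to \(L\) suffices. An explicit inversion for such paths was given by T.~Lyons and W.~Xu \cite{LX11}. For monotone paths, the work of I.~Krasikov and Y.~Roditty \cite{KR97} on reconstructing a sequence from its subsequences shows that \(O(\sqrt L)\) levels are enough. That argument uses the position of a letter in the word, which is a coordinate of the signature only for monotone paths.

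The general question is an older one in group theory. Let \(F\) be the free group on two generators, let \(\gamma_1=F\) and \(\gamma_{n+1}=[\gamma_n,F]\) be its lower central series, and put
\begin{equation}\label{eq:alpha}
    \alpha(n):=\min\{|w| \mid w\in\gamma_n,\ w\neq 1\},
\end{equation}
where \(|w|\) is the length of the reduced word. By the theorem of W.~Magnus and E.~Witt, \(\alpha(n)\) is the least length of a non-trivial reduced lattice path whose signature vanishes on the levels \(1,\dots,n-1\).

R.~H.~Fox \cite{Fox53} obtained \(\alpha(n)\geq n/2\) from his free differential calculus, and J.~Malestein and A.~Putman \cite{MP10} improved this to \(\alpha(n)\geq n\). Balanced commutators give a quadratic upper bound. A.~Elkasapy and A.~Thom \cite{ET15} studied the exponent
\[
    \lim_{n\to\infty}\frac{\log\alpha(n)}{\log n}
\]
and showed that it is below \(1.442\). A.~Elkasapy \cite{Elk16} lowered the bound to \(\log 2/\log\frac{1+\sqrt5}{2}=1.4404\ldots\), and his words underlie G.~Kuperberg's improvement of the Solovay--Kitaev algorithm \cite{Kup23}. These works leave open whether the exponent exceeds one. To our knowledge, it was not even known whether \(\alpha(n)/n\) is unbounded.

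We prove that the exponent exceeds one. The gain we obtain is explicit but small, and the exact value of the exponent remains open.

Our approach is modelled on \cite{Med26}. There, a measure induced by the path is multiplied by a cutoff, the cutoff is replaced by a signature polynomial, and integration along the path turns the result into a linear functional of the full signature. Polynomial approximation plays a related part in the uniqueness proofs \cite{BGLY16,STT26}. In all these arguments the degree of the polynomial is immaterial. For \eqref{eq:alpha} it is the quantity to be estimated, and naive interpolation at \(L\) points costs a degree of order at least \(L\).

The main observation is that interpolation is this expensive only along algebraic curves which contain many points of the path. Such curves are permuted by the generators of \(F\), and the stabiliser of a curve is abelian. A path can therefore follow a small family of curves for a long time only by being periodic, and periodic stretches are removed by finite differences. As a result, the measures induced by an unusually short word in \(\gamma_n\) can be restricted to the cosets of \(\gamma_k\), with \(k\) comparable to \(n\), while almost all their vanishing moments are retained. A count of moments against supports shows that this is impossible.

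\section{Preliminaries}
\label{sec:preliminaries}

We write \(|X|\) for the cardinality of a set \(X\). The free generators of \(F\) are \(a\) and \(b\), and \(x\) always stands for one of them. Background on this section can be found in \cite[Chapter 5]{MKS66} and \cite{Reu93}.

\subsection{The signature of a word}

Let \(e_a,e_b\) be the standard basis of \(\mathbb R^2\). By Chen's identity, the signature of the lattice path described by a word is given by the homomorphism
\[
    S\colon F\to T((\mathbb R^2))=\prod_{i\geq0}(\mathbb R^2)^{\otimes i},\qquad S(x)=\exp(e_x),
\]
into the units of the tensor series algebra. We write \(S_i\) for its \(i\)th level and \(S_{<j}\) for its truncation to the levels \(0,\dots,j-1\). All coordinates of \(S(g)\) are rational.

\begin{theorem}[Magnus, Witt; see \protect{\cite[Chapter 5]{MKS66}}]\label{thm:magnus}
    An element \(g\) of a free group of finite rank lies in the \(j\)th term of the lower central series if and only if \(S_{<j}(g)=1\).
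\end{theorem}

The theorem is usually stated for the homomorphism \(x\mapsto1+e_x\). The two versions differ by the filtered automorphism \(e_x\mapsto\exp(e_x)-1\). It follows that \(S_{<j}\) embeds the nilpotent group
\[
    G_j:=F/\gamma_j
\]
into the truncated tensor algebra, and that \(G_j\) is torsion-free.

A \emph{signature polynomial of degree at most \(D\)} is a function \(F\to\mathbb C\) which is a complex linear combination of coordinates of \(S_0,\dots,S_D\). By the shuffle identity, the product of signature polynomials of degrees at most \(D\) and \(D'\) is a signature polynomial of degree at most \(D+D'\).

\subsection{Measures and cutoffs}

A \emph{measure} will be a finitely supported complex measure on \(F\), that is, an element of the group algebra \(\mathbb C[F]\). We write \(\mu g\) for the right translate of \(\mu\) by \(g\in F\), and \(\varphi\mu\) for the measure with density \(\varphi\) with respect to \(\mu\). The \emph{order} of \(\mu\) is
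\[
    \ord\mu:=\inf\Bigl\{i\geq0 \Bigm| \int S_i\,\mathrm d\mu\neq0\Bigr\}\in\{0,1,\dots,\infty\}.
\]
Linearity, Chen's identity and the shuffle identity give, respectively,
\begin{equation}\label{eq:order-rules}
    \ord(\mu+\nu)\geq\min\{\ord\mu,\ord\nu\},\qquad
    \ord(\mu g)=\ord\mu,\qquad
    \ord(\varphi\mu)\geq\ord\mu-D,
\end{equation}
where \(\varphi\) is a signature polynomial of degree at most \(D\). We identify subsets of \(G_j\) with their preimages in \(F\). The restrictions \(\mu|_p\) to the cosets \(p\in G_j\) are called the \emph{\(j\)-pieces} of \(\mu\).

\begin{lemma}[Elementary cutoffs]\label{lem:cutoff}
    Let \(j\geq1\).
    \begin{enumerate}[label=(\roman*)]
        \item For \(p\in G_j\) and a finite set \(X\subseteq G_j\setminus\{p\}\), there is a signature polynomial of degree at most \(j|X|\) which is constant on the cosets of \(\gamma_j\), equals one on \(p\) and vanishes on \(X\).
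        \item If \(\ord\mu\geq\theta\) and at most \(B\) of the \(j\)-pieces of \(\mu\) have order less than \(\theta\), then every \(j\)-piece of \(\mu\) has order at least \(\theta-Bj\).
    \end{enumerate}
\end{lemma}
\begin{proof}
    By \cref{thm:magnus}, for every \(p'\in X\) some linear functional of \(S_{<j}\) equals one on \(p\) and zero on \(p'\). The product of these functionals proves (i). For (ii), let \(\mu|_p\) be one of the exceptional pieces, and let \(\varphi\) be given by (i) with \(X\) the set of the other exceptional cosets. Then \(\varphi\mu\) has order at least \(\theta-Bj\), and it differs from \(\mu|_p\) by a linear combination of pieces of order at least \(\theta\).
\end{proof}

\subsection{Words, graphs and associated measures}

Graphs may have loops and multiple edges, and a \emph{cycle} is an embedded circle. If \(F\) acts from the right on a set, we regard the set as a graph with an edge \((p,x)\) from \(p\) to \(px\) for each point \(p\) and each generator \(x\). There are four \emph{directions} at every vertex: the outgoing and the incoming edge for each generator. A non-empty path without backtracking spells a non-trivial reduced word. Hence the fundamental group of every connected subgraph embeds into \(F\), see \cite{Sta83}. For a normal subgroup \(\Lambda\), the action on \(F/\Lambda\) gives the Cayley graph \(\Cay(F/\Lambda)\). If \(\Lambda\subseteq\gamma_j\), all its cycles have at least \(\alpha(j)\) edges.

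Let \(w\) be a reduced word of length \(L\) with prefixes \(1=w_0,w_1,\dots,w_L=w\). The discrete counterparts of the Stieltjes measures of the two coordinates of the path are
\[
    \mu_x:=\sum_{i\,:\,w_i=w_{i-1}x}w_{i-1}\;-\sum_{i\,:\,w_i=w_{i-1}x^{-1}}w_i .
\]
These are the Fox derivatives of \(w\) \cite{Fox53}. Their supports have \(L\) points in total. Telescoping gives
\begin{equation}\label{eq:fox}
    w-1=\mu_a(a-1)+\mu_b(b-1),
\end{equation}
and applying \(S\) glues the signatures of the prefixes to the full signature:
\[
    S(w)-1=\sum_x\Bigl(\int S\,\mathrm d\mu_x\Bigr)\otimes\bigl(\exp(e_x)-1\bigr).
\]
The two summands end in different letters and cannot cancel. Consequently,
\begin{equation}\label{eq:initial-order}
    w\in\gamma_n\quad\Longrightarrow\quad\ord\mu_a,\ \ord\mu_b\geq n-1 .
\end{equation}
For \(w\in\gamma_n\), \(j\leq n\) and \(p\in G_j\), restricting \eqref{eq:fox} to \(p\) yields the conservation law
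\begin{equation}\label{eq:kirchhoff}
    \ord\sum_x\Bigl((\mu_x|_{px^{-1}})\,x-\mu_x|_p\Bigr)\geq n,
\end{equation}
since the sum equals either \(0\) or \(w-1\).

\section{The superlinear bound and its proof}
\label{sec:main}

The bounds recalled in \cref{sec:motivation} read as follows.

\begin{theorem}[\protect{\cite{MP10}, \cite{Elk16}}]
    One has \(n\leq\alpha(n)\leq n^{\beta+o(1)}\), where \(\beta=\log2/\log\frac{1+\sqrt5}{2}\).
\end{theorem}

From now on, \(n\geq2\), the word \(w\) is a shortest non-trivial element of \(\gamma_n\), and \(L:=|w|=\alpha(n)\). We record how much of \eqref{eq:initial-order} survives localisation to the cosets of \(\gamma_j\) by
\[
    \theta_j:=\min\Bigl\{n-1,\ \min_{x}\min_{p\in G_j}\ord(\mu_x|_p)\Bigr\},\qquad1\leq j\leq n .
\]
Thus \(\theta_1=n-1\). We fix the constants
\[
    c:=2\cdot10^{-5},\qquad Q_0:=10^{1000}.
\]

\begin{definition}
    The integer \(n\) is \emph{extremal} if \(\alpha(i)\geq\alpha(n)(i/n)^{1+c}\) for all \(1\leq i\leq n\).
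\end{definition}

\subsection{Technical prerequisites}

We need an upper and a lower estimate for \(\theta_j\). The upper one holds for every \(n\geq2\).

\begin{lemma}[Vanishing moments force a large support]\label{lem:moments}
    For \(1\leq k\leq n\),
    \[
        \theta_k\leq\frac56\,\eta L,\qquad\text{where}\quad\eta:=\max_{k\leq i\leq n}\frac{i}{\alpha(i)} .
    \]
\end{lemma}

\begin{proof}
    A \emph{flow} on a Cayley graph is a finitely supported real function \(z\) on its edges such that \(\sum_x\bigl(z(px^{-1},x)-z(p,x)\bigr)=0\) at every vertex \(p\). The support of a non-zero flow contains a cycle.

    By minimality, \(w\) is cyclically reduced and has no proper non-empty subword in \(\gamma_n\). It therefore traces a cycle in \(\Cay(G_n)\). The masses \(z(p,x):=\mu_x(p)\) form a non-zero integer flow with \(\sum|z|=L\). We shall move this flow down to \(\Cay(G_k)\).

    \medskip
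    \noindent\textit{The tower.} List the coordinates of \(S_k,\dots,S_{n-1}\) as \(f_1,\dots,f_R\), in order of non-decreasing level. Put \(\Lambda_0:=\gamma_k\) and \(\Lambda_r:=\{g\in\Lambda_{r-1}\mid f_r(g)=0\}\), so that \(\Lambda_R=\gamma_n\). Let \(f=f_r\) have level \(i\). Chen's identity gives \(f(gh)=f(g)+f(h)\) for \(g\in F\) and \(h\in\gamma_i\). Hence the \(\Lambda_r\) are subgroups, and they are normal because \(\gamma_{i+1}\subseteq\Lambda_r\subseteq\Lambda_{r-1}\subseteq\gamma_i\). The function \(f\) descends to \(F/\Lambda_r\) and is injective on each fibre of \(F/\Lambda_r\to F/\Lambda_{r-1}\). The increment \(f(px)-f(p)\) depends only on \(S_{<i}(p)\), so it is constant on each fibre.

    Given a non-zero flow \(z\) on \(\Cay(F/\Lambda_r)\), consider its moments along the fibres,
    \[
        z^{(t)}(\bar p,x):=\sum_{p\mapsto\bar p}f(p)^t\,z(p,x),\qquad\bar p\in F/\Lambda_{r-1},\quad t\geq0 .
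    \]
    Vandermonde matrices are invertible, so there is a least \(t\) with \(z^{(t)}\neq0\). It has the following properties.
    \begin{enumerate}[label=(\alph*)]
        \item The function \(z^{(t)}\) is a flow. Indeed, multiply the flow equation at \(p\) by \(f(p)^t\) and sum over a fibre. In the incoming terms, \(f(p)^t\) may be replaced by \(f(px^{-1})^t\), because the increment is constant and the lower moments vanish.
        \item Above each edge of \(\supp z^{(t)}\) lie at least \(t+1\) edges of \(\supp z\), again by Vandermonde.
        \item If \(z\) is integer valued and \(t\geq1\), the sum of \(|z|\) above each edge of \(\supp z^{(t)}\) is at least \(2t\). Indeed, the positive and negative parts of \(z\) give two different multisets of values of \(f\). They have a common size \(s\) and equal power sums in the degrees \(1,\dots,t-1\). Newton's identities force \(s\geq t\).
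    \end{enumerate}

    \noindent\textit{The count.} Starting from the flow of \(w\), replace \(z\) by \(z^{(t)}\) successively for \(r=R,\dots,1\). A step with \(t=0\) is a pushforward. It preserves integrality and increases neither \(\sum|z|\) nor \(|\supp z|\). Let \(t_1,\dots,t_h\) be the non-zero exponents, in the order in which they occur. Let \(i_1,\dots,i_h\) be the corresponding levels, and let \(s_l\) be the size of the support just after the \(l\)th of these steps.

    The final flow is non-zero and has the form \((p,x)\mapsto\int_p\varphi\,\mathrm d\mu_x\) for \(p\in G_k\), where \(\varphi\) is a signature polynomial of degree at most \(\sum_lt_li_l\). Thus \(\theta_k\leq\sum_lt_li_l\), and we may assume \(h\geq1\). By (a) we have \(s_l\geq\alpha(i_l)\geq i_l/\eta\). By (b) we have \(t_ls_l\leq s_{l-1}-s_l\) for \(l\geq2\). By (c) we have \(s_1\leq L/(2t_1)\). Summing,
    \begin{equation}\label{eq:count}
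        \theta_k\leq\eta\bigl(t_1\alpha(i_1)+s_1\bigr).
    \end{equation}
    If \(t_1\geq2\), the bracket is at most \((t_1+1)s_1\leq\frac34L\).

    If \(t_1=1\), the flow of \(w\) vanishes on \(\Cay(F/\Lambda)\) for some \(\Lambda\subseteq\gamma_{i_1}\). The connected subgraph traced there by \(w\) has at most \(L/2\) edges, since each edge is used at least twice. All its degrees are at least two. It is not a single cycle, because a cyclically reduced word would run around it in one direction and have non-zero flow. So it contains either two edge-disjoint cycles or three internally disjoint paths with common endpoints. In both cases it has at least \(\frac32\alpha(i_1)\) edges. Hence \(\alpha(i_1)\leq L/3\), and the bracket in \eqref{eq:count} is at most \(L/3+L/2\).
\end{proof}

\begin{remark}
    Towers of infinite cyclic covers are a classical device, see \cite{How81}. Property (c) is the elementary lower bound in the Prouhet--Tarry--Escott problem \cite{BI94}. The inequality \(L\geq3\alpha(i_1)\) is the girth estimate used for the derived series in \cite{ET15}.
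\end{remark}

\cref{lem:moments} is useful only when \(k\) is large, since otherwise \(\eta\) is governed by short words. The next statement allows us to increase \(k\).

\begin{proposition}[Localisation]\label{prop:localisation}
    Let \(n\) be extremal, let \(j\geq1\) be an integer with \(Q:=n/j\geq Q_0\), and put \(q:=\lfloor Q^{1/200}\rfloor\). Then
    \[
        \theta_{qj}\geq\theta_j-\frac{3n}{q}.
    \]
\end{proposition}

Its proof occupies \cref{sec:technical}.

\subsection{The proof of the superlinear bound}

\begin{theorem}[Superlinear bound]\label{thm:main}
    There is a constant \(\kappa>0\) such that
    \[
        \alpha(n)\geq\kappa\,n^{1+c}\qquad\text{for all }n\geq1,
    \]
    where \(c=2\cdot10^{-5}\).
\end{theorem}

The consequence for signatures is uniform in the dimension.

\begin{corollary}\label{cor:lattice}
    There is an absolute constant \(\kappa'\) such that, for all \(d,L\geq1\), two reduced lattice paths in \(\mathbb Z^d\) which start at the origin and have length at most \(L\) coincide if their signatures agree on all levels up to \(\kappa'L^{1-10^{-5}}\).
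\end{corollary}

\begin{proof}[Proof of \cref{thm:main}]
    Suppose that \(\inf_n\alpha(n)/n^{1+c}=0\). This positive sequence then attains a new minimum infinitely often, so there is an extremal \(n\geq Q_0\). Define \(j_0:=1\). As long as \(n/j_l\geq Q_0\), put
    \[
        q_l:=\lfloor(n/j_l)^{1/200}\rfloor,\qquad j_{l+1}:=q_lj_l .
    \]
    The recursion stops at an integer \(k\) with \(n/Q_0<k\leq n\).

    \medskip
    \noindent\textit{Lower bound.} The ratios \(n/j_l\) which define the \(q_l\) are at least \(Q_0\), and each is at least twice the next. Since \(q_l\geq\frac12(n/j_l)^{1/200}\), we have
    \[
        \sum_l\frac3{q_l}\leq6\cdot10^{-5}\sum_{i\geq0}2^{-i/200}<\frac1{50}.
    \]
    Now \(\theta_1=n-1\) and \cref{prop:localisation} give \(\theta_k\geq n-1-n/50>\frac9{10}n\).

    \medskip
    \noindent\textit{Upper bound.} For \(k\leq i\leq n\), extremality gives
    \[
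        \frac{i}{\alpha(i)}\leq\frac nL\Bigl(\frac ni\Bigr)^{c}\leq\frac nL\,Q_0^{\,c}=10^{1/50}\,\frac nL<\frac{21}{20}\,\frac nL .
    \]
    Hence \(\theta_k\leq\frac78n\) by \cref{lem:moments}. The two bounds contradict each other.
\end{proof}

\begin{proof}[Proof of \cref{cor:lattice}]
    Let \(u\neq v\) be reduced words of length at most \(L\) whose signatures agree up to level \(N\). They involve at most \(2L\) generators. By \cref{thm:magnus}, \(uv^{-1}\) lies in the \((N+1)\)st term of the lower central series of the free group on these generators.

    Put \(h:=\lceil\log_2(2L)\rceil\). The \(2^h\) elements \(g\,ab^{-1}g^{-1}\), with \(g\) a positive word of length \(h\) in \(a\) and \(b\), freely generate a subgroup of \(F\). Indeed, they form a basis of the fundamental group of a binary tree with a cycle \(ab^{-1}\) attached at each leaf, and in this graph paths without backtracking spell reduced words. Substituting these elements for the generators sends \(uv^{-1}\) to a non-trivial element of \(\gamma_{N+1}\). Therefore
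    \[
        \kappa(N+1)^{1+c}\leq2L(2h+2).
    \]
    The claim follows because \(1/(1+c)<1-10^{-5}\).
\end{proof}

\begin{remark}
    Taking one of the two paths to be trivial shows that \cref{thm:main}, with the exponent \(1+10^{-5}\), holds in all free groups with a constant independent of the rank. We have not tried to optimise \(c\).
\end{remark}

\section{Proof of the localisation proposition}
\label{sec:technical}

Let \(n,j,Q,q\) be as in \cref{prop:localisation}, and set
\[
    J:=qj,\qquad K:=q^4j,\qquad A:=q^7,\qquad m:=qQ,\qquad\rho:=\frac{Q}{2q^2},\qquad\delta:=\frac nq .
\]
We have \(q\geq10^5\), \(Q\geq q^{200}\) and \(Q^c\leq q/2\). Direct substitution gives
\begin{gather}
    3A^6<m,\qquad m/A^2\leq\rho,\qquad K\leq\min\{n,Aj\},\label{eq:sizes}\\
    \max\bigl\{3mK/A,\ \rho J,\ A^{16}K\bigr\}\leq\delta/2 .\label{eq:degrees}
\end{gather}
Extremality gives \(\alpha(j)\geq LQ^{-1-c}\) and \(\alpha(K)\geq Lq^4Q^{-1-c}\). It is used only through the consequences
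\begin{equation}\label{eq:girths}
    L/\alpha(j)+1\leq m,\qquad16L/\rho<\alpha(K).
\end{equation}

We work in \(G_K\). A \emph{fibre}, denoted by \(P\), is a fibre of the projection \(G_K\to G_j\). Let \(X_x\subseteq G_K\) be the image of \(\supp\mu_x\). Two distinct prefixes of \(w\) in the same coset of \(\gamma_j\) differ in length by at least \(\alpha(j)\). Thus
\begin{equation}\label{eq:fibre-size}
    |X_a|+|X_b|\leq L,\qquad|X_x\cap P|\leq m\quad\text{for every fibre }P.
\end{equation}

\begin{definition}
    A measure is \emph{negligible} if its order is at least \(\theta_j-\delta\). An edge \((p,x)\) of \(\Cay(G_K)\) is \emph{visible} if \(\mu_x|_p\) is not negligible.
\end{definition}

By \eqref{eq:order-rules}, the negligible measures form a vector space which is invariant under right translations. It contains the sums in \eqref{eq:kirchhoff}. It also contains \(\varphi\mu_x|_P\) whenever \(P\) is a fibre and \(\varphi\) is a signature polynomial of degree at most \(\delta\).

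\medskip
\noindent The proof has four parts.
\begin{itemize}
    \item In \cref{subsec:curves} we introduce a translation invariant family of curves in \(G_K\) with abelian stabilisers.
    \item In \cref{subsec:interpolation} we construct cutoffs which show that the visible edges in a fibre lie on few curves.
    \item In \cref{subsec:graph} we arrange the curves which obstruct the passage from \(j\) to \(J\) in a graph, and show that each component has at most one cycle.
    \item In \cref{subsec:periodic} we deduce that the measures on these curves are sparse or essentially periodic, and finish the proof.
\end{itemize}

\subsection{Curves in the nilpotent quotient}
\label{subsec:curves}

Choose two linear functionals on the truncated tensor algebra of levels \(0,\dots,K-1\) whose complex coefficients are, taken together, algebraically independent over \(\mathbb Q\). We identify \(G_K\) with its image under \(S_{<K}\) and obtain a map
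\[
    \pi\colon G_K\to\mathbb C^2 .
\]
It is injective because signatures of words are rational. If \(R\) is a polynomial of degree \(D\) on \(\mathbb C^2\), then \(R\circ\pi\) is a signature polynomial of degree at most \(DK\) which is constant on the cosets of \(\gamma_K\).

\begin{definition}
    A \emph{curve} is a set \(C=\pi^{-1}(Z)\subseteq G_K\) with more than \(A^2\) points, where \(Z\subseteq\mathbb C^2\) is an irreducible algebraic curve of degree at most \(A\).
\end{definition}

By B\'ezout's theorem, two distinct irreducible plane curves of degree at most \(A\) share at most \(A^2\) points. So \(C\) determines \(Z\), and distinct curves in \(G_K\) share at most \(A^2\) points.

\begin{lemma}\label{lem:curves}
    Let \(C\) be a curve.
    \begin{enumerate}[label=(\roman*)]
        \item For every \(g\in G_K\), the translate \(Cg\) is a curve.
        \item For \(i\leq K\), a coset of \(\gamma_i\) contains either all of \(C\) or at most \(A^2\) points of \(C\).
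        \item The stabiliser \(H:=\{g\in G_K\mid Cg=C\}\) is abelian.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Write \(C=\pi^{-1}(Z)\). Suppose that \(\pi'\) is another pair of functionals with algebraically independent coefficients. Some field automorphism \(\sigma\) of \(\mathbb C\) carries the coefficients of \(\pi\) to those of \(\pi'\). By rationality, \(\pi'=\sigma\circ\pi\) on \(G_K\). Moreover, \(\sigma(Z)\) is an irreducible curve of the same degree as \(Z\).

    For (i), take \(\pi'(p):=\pi(pg)\). This is admissible because right multiplication by \(g\) is an invertible rational linear map of the truncated tensor algebra. We obtain \(Cg=\pi^{-1}(\sigma(Z))\).

    For (ii), suppose that a coset contains more than \(A^2\) points of \(C\) but misses some \(p\in C\). Choose a rational linear functional \(f\) of \(S_{<i}\) which vanishes on the coset and has \(f(p)=1\). For \(\lambda\in\mathbb Q^2\), the pair \(\pi':=\pi+f\lambda\) is admissible and agrees with \(\pi\) on the coset. Hence \(\sigma(Z)\) and \(Z\) share more than \(A^2\) points, so they coincide. It follows that \(\pi(p)+\lambda\in Z\) for every \(\lambda\in\mathbb Q^2\), which is impossible.

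    For (iii), suppose that the nilpotent group \(H\) is not abelian. Choose a non-central \(u\in H\) and a central \(v\in H\setminus\{1\}\). Their logarithms in the truncated tensor algebra commute. They are linearly independent, since otherwise \(u\) would be central. For \(p\in C\), the polynomial map
    \[
        (s,t)\mapsto\pi\bigl(p\otimes\exp(s\log u+t\log v)\bigr)
    \]
    sends \(\mathbb Z^2\), and hence all of \(\mathbb C^2\), into \(Z\). But the rational vectors \(p\otimes\log u\) and \(p\otimes\log v\) are linearly independent. By the choice of \(\pi\), the Jacobian determinant of the map at the origin is therefore non-zero. This is a contradiction.
\end{proof}

\subsection{Localisation and interpolation}
\label{subsec:interpolation}

The next lemma takes the place of the Stone--Weierstrass theorem. It is a crude instance of the principle behind the Cayley--Bacharach theorems \cite{EGH96}: a small set on which interpolation fails has many points on a curve of low degree.

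\begin{lemma}[Cutoffs in the plane]\label{lem:plane}
    Let \(X\subseteq\mathbb C^2\) have at most \(m\) points, and let \(p\in X\). Suppose that every irreducible curve of degree at most \(A\) through \(p\) contains fewer than \(m/A^2\) points of \(X\). Then some polynomial of degree at most \(3m/A+A\) vanishes on \(X\setminus\{p\}\) but not at \(p\).
\end{lemma}
\begin{proof}
    The polynomials of degree at most \(A\) form a space of dimension \(D=(A+1)(A+2)/2\). Start with \(X':=X\setminus\{p\}\). If no non-zero element of this space vanishes on \(X'\), then the evaluations at some \(D\) points of \(X'\) form a basis of its dual. The polynomials of the dual basis sum to \(1\). One of them is therefore non-zero at \(p\), and it vanishes at \(D-1\geq A^2/2\) points of \(X'\). Keep it as a factor, delete these points from \(X'\), and repeat. There are at most \(2m/A^2\) rounds, so the factors have total degree at most \(2m/A\).

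    The remaining points lie on irreducible curves whose degrees sum to at most \(A\). We multiply by the equations of those curves which miss \(p\). The curves through \(p\) contain at most \(A\cdot m/A^2\) remaining points, and we use one affine linear factor for each of these points.
\end{proof}

We call a pair \((C,x)\) \emph{rich} if the curve \(C\) is contained in a fibre and \(|C\cap X_x|\geq m/A^2\).

\begin{lemma}\label{lem:rich}
    Let \(P\) be a fibre and \(x\) a generator.
    \begin{enumerate}[label=(\roman*)]
        \item If \(p\in P\) and \((p,x)\) is visible, then \(p\) lies on a curve \(C\subseteq P\) such that \((C,x)\) is rich.
        \item For \(\rho'\geq m/A^2\), at most \(2|X_x\cap P|/\rho'\) curves \(C\subseteq P\) satisfy \(|C\cap X_x|\geq\rho'\). In particular, \((C,x)\) is rich for at most \(2A^2\) curves \(C\subseteq P\).
    \end{enumerate}
\end{lemma}
\begin{proof}
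    For (i), suppose that \cref{lem:plane} applies to the set \(\pi(X_x\cap P)\) and the point \(\pi(p)\). Composing the resulting polynomial with \(\pi\) gives a signature polynomial \(\varphi\) of degree at most \((3m/A+A)K\), which is at most \(\delta\) by \eqref{eq:degrees}. Then \(\varphi\mu_x|_P=\varphi(p)\mu_x|_p\) is negligible, contrary to visibility. Hence some irreducible plane curve of degree at most \(A\) through \(\pi(p)\) contains at least \(m/A^2>A^2\) points of \(\pi(X_x\cap P)\). Its preimage is a curve, and it lies in \(P\) by \cref{lem:curves}(ii).

    For (ii), put \(M:=|X_x\cap P|\), which we may assume to be positive, and \(r:=\lceil2M/\rho'\rceil\leq2A^2\). By \eqref{eq:sizes} we have \(rA^2<\rho'\). If there were \(r\) such curves, they would cover at least \(r\rho'-r^2A^2/2>r\rho'/2\geq M\) points of \(X_x\cap P\), which is impossible.
\end{proof}

We can now localise to a single curve. Let \(C\) be a curve in a fibre \(P\). Multiply the equations of the plane curves belonging to those \(C'\subseteq P\) for which \(C'\neq C\) and \((C',x)\) is rich. The product has degree at most \(2A^3\). Let \(\varphi_{C,x}\) be its composition with \(\pi\). By \cref{lem:rich} and B\'ezout's theorem,
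\begin{enumerate}[label=(C\arabic*)]
    \item\label{C:degree} \(\varphi_{C,x}\) is a signature polynomial of degree at most \(2A^3K\), constant on the cosets of \(\gamma_K\);
    \item\label{C:outside} it vanishes at every \(p\in P\setminus C\) for which \((p,x)\) is visible;
    \item\label{C:inside} it vanishes at no more than \(2A^4\) points of \(C\).
\end{enumerate}

\subsection{Construction of a graph of curves}
\label{subsec:graph}

A curve is \emph{transversal} if it is contained in a coset of \(\gamma_j\) but not in a coset of \(\gamma_J\). By \cref{lem:curves}(i), \(F\) acts on the transversal curves. They thus form a graph with edges \((C,x)\) from \(C\) to \(Cx\). We call such an edge \emph{essential} if \((p,x)\) is visible for more than \(2A^4\) points \(p\in C\). Let \(\mathcal E\) be the graph formed by the essential edges and their endpoints.

\begin{claim}\label{claim:essential}
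    Every essential edge \((C,x)\) satisfies \(|C\cap X_x|\geq\rho\). In particular, it is rich, and \(\mathcal E\) has at most \(2L/\rho\) edges.
\end{claim}
\begin{proof}
    Let \(P\) be the fibre containing \(C\). By \ref{C:inside}, there is a visible edge \((p,x)\) with \(p\in C\) and \(\varphi_{C,x}(p)\neq0\). Suppose that \(|C\cap X_x|<\rho\).

    We apply \cref{lem:cutoff}(i) twice. At level \(J\), it removes the points of \(C\cap X_x\) outside the coset \(p\gamma_J\). At level \(K\), it removes the points of \(C\setminus\{p\}\) inside that coset, of which there are at most \(A^2\) by \cref{lem:curves}(ii). Let \(\varphi\) be the product of these two cutoffs and \(\varphi_{C,x}\). By \ref{C:degree} and \eqref{eq:degrees}, its degree is at most
    \[
        \rho J+A^2K+2A^3K\leq\delta .
    \]
    So \(\varphi\mu_x|_P\) is negligible. By \ref{C:outside} and the choice of the cutoffs, all its \(K\)-pieces away from \(p\) are negligible too. Hence \(\varphi(p)\mu_x|_p\) is negligible, a contradiction.

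    The remaining assertions follow from \eqref{eq:sizes}, \cref{lem:rich}(ii) and \eqref{eq:fibre-size}.
\end{proof}

\begin{claim}\label{claim:one-cycle}
    Every component of \(\mathcal E\) contains at most one cycle. The word spelled by such a cycle has infinite order in \(G_K\).
\end{claim}
\begin{proof}
    Let a component have \(E\) edges. Then \(8E<\alpha(K)\) by \cref{claim:essential} and \eqref{eq:girths}. Suppose that its fundamental group has rank at least two. A spanning tree then provides two closed paths at a vertex \(C\), each of length at most \(2E\), which spell non-commuting elements \(u,v\in F\). Both stabilise \(C\). By \cref{lem:curves}(iii), the commutator \([u,v]\) is a non-trivial element of \(\gamma_K\) of length at most \(8E\), which is impossible.

    A cycle spells a non-trivial word of length at most \(E<\alpha(K)\). This word is non-trivial in the torsion-free group \(G_K\).
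\end{proof}

A \emph{leak} is a pair \((C,p)\), with \(C\) a vertex of \(\mathcal E\) and \(p\in C\), such that one of the four directions is visible at \(p\) but not essential at \(C\). We need to bound the number of leaks in terms of \(A\) alone, although the size of \(\mathcal E\) need not be so bounded. We use the following fact, which is proved in Appendix~\ref{app:branch}.

\begin{lemma}\label{lem:branch}
    Let \(M,g\geq1\). Suppose that a finite graph has at most \(Mg\) edges, minimal degree at least two, and no cycle with fewer than \(g\) edges. Then at most \(100M^2\) of its vertices have degree greater than two.
\end{lemma}

\begin{claim}\label{claim:leaks}
    There are at most \(A^{11}\) leaks.
\end{claim}
\begin{proof}
    Let \(\mathcal G\subseteq\Cay(G_j)\) be the image of the visible edges. By \eqref{eq:kirchhoff}, no point of \(G_K\) has exactly one visible direction. Hence \(\mathcal G\) has minimal degree at least two. By \cref{lem:rich}(i), every edge \((P,x)\) of \(\mathcal G\) satisfies \(|X_x\cap P|\geq m/A^2\). By \eqref{eq:fibre-size} and \eqref{eq:girths}, \(\mathcal G\) therefore has at most \(A^2L/m\leq A^2\alpha(j)\) edges. \cref{lem:branch} shows that at most \(100A^4\) of its vertices have degree greater than two.

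    Every vertex \(C\) of \(\mathcal E\) is contained in a fibre \(P\) which is a vertex of \(\mathcal G\). Suppose that \(P\) has degree two. Only two directions can then be visible at points of \(P\), and at each point either both or neither of them is visible. One of them is essential at \(C\), so both are. Thus there is no leak at \(C\).

    Any other fibre contains at most \(4\cdot2A^2\) vertices of \(\mathcal E\), because each of them is an endpoint of a rich edge in one of the four directions. Each vertex has at most \(4\cdot2A^4\) leaks. The total is at most \(6400A^{10}\leq A^{11}\).
\end{proof}

\subsection{Removal of the periodic part}
\label{subsec:periodic}

Summing the conservation law over trees in \(\mathcal E\) shows that the measures on essential edges have a simple form.

\begin{lemma}\label{lem:sparse-or-periodic}
    Let \((C,x)\) be an essential edge.
    \begin{enumerate}[label=(\roman*)]
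        \item If it lies on no cycle of \(\mathcal E\), then \((p,x)\) is visible for at most \(A^{11}\) points \(p\in C\).
        \item Otherwise, let \(u\) be the word spelled by its cycle, starting at \(C\) with this edge. Then \(Cu=C\), and
        \begin{equation}\label{eq:periodic}
            (\mu_x|_{pu^{-1}})\,u-\mu_x|_p
        \end{equation}
        is negligible for all but at most \(A^{11}\) points \(p\in C\).
    \end{enumerate}
\end{lemma}
\begin{proof}
    Delete the edge \((C,x)\) from its component and apply \cref{claim:one-cycle}. In case (i), one of the two resulting parts is a tree \(T\), and we let \(C_0\) be the endpoint of the deleted edge which lies in \(T\). In case (ii), the result is a tree \(T\), and we put \(C_0:=C\). For a vertex \(C'\) of \(T\), let \(g_{C'}\in F\) be the word spelled by the path from \(C'\) to \(C_0\) in \(T\), so that \(C'g_{C'}=C_0\).

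    For \(p\in C_0\), consider the set of pairs
    \[
        T_p:=\bigl\{(C',pg_{C'}^{-1})\bigm|C'\text{ is a vertex of }T\bigr\}.
    \]
    These sets are pairwise disjoint. By \cref{claim:leaks}, all but at most \(A^{11}\) of them contain no leak. Fix \(p\) such that \(T_p\) contains none.

    Take the sum in \eqref{eq:kirchhoff} at the point \(pg_{C'}^{-1}\), translate it on the right by \(g_{C'}\), and add over the vertices \(C'\) of \(T\). The result is negligible. For an edge \((C',x')\) of \(T\) we have \(g_{C'}=x'g_{C'x'}\), so its two contributions cancel. Directions which are not essential contribute negligible measures, since \(T_p\) contains no leak. The contribution of the deleted edge is therefore negligible.

    In case (i), this contribution is \(-\mu_x|_p\) if \(C_0=C\), and it is \((\mu_x|_{px^{-1}})x\) if \(C_0=Cx\). In case (ii), we have \(u=xg_{Cx}\), and the contribution is \eqref{eq:periodic}.
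\end{proof}

\begin{lemma}\label{lem:transversal}
    For every transversal curve \(C\) and every generator \(x\), at most \(A^{11}\) points \(p\in C\) satisfy \(\ord(\mu_x|_p)<\theta_j-2\delta\).
\end{lemma}
\begin{proof}
    At any such point the edge \((p,x)\) is visible. We may therefore assume that \((C,x)\) is essential and that we are in case (ii) of \cref{lem:sparse-or-periodic}. Let \(P\) be the fibre containing \(C\), and put
    \[
        \varphi:=\varphi_{C,x},\qquad\nu:=\varphi\mu_x|_C,\qquad D:=A^5,\qquad\tilde\nu:=\nu\,(u-1)^D .
    \]
    By \ref{C:degree} and \eqref{eq:degrees}, \(\varphi\mu_x|_P\) is negligible. By \ref{C:outside}, so is \(\nu\), and hence so is \(\tilde\nu\).

    Since \(Cu=C\subseteq P\), we have \(u\in\gamma_j\). The coordinates of \(pu^s=p\otimes\exp(s\log u)\) are thus polynomials in \(s\) of degree at most \(K/j\leq A\). Consequently, \(s\mapsto\varphi(pu^s)\) is a polynomial of degree at most \(2A^4<D\).

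    The measure \(\tilde\nu\) is supported in \(C\), and for \(p\in C\) we have
    \begin{equation}\label{eq:difference}
        \tilde\nu|_p=\sum_{s=0}^D(-1)^{D-s}\binom Ds\varphi(pu^{-s})\,(\mu_x|_{pu^{-s}})\,u^s .
    \end{equation}
    Suppose that \eqref{eq:periodic} is negligible at each of the points \(p,pu^{-1},\dots,pu^{-(D-1)}\). Then every measure \((\mu_x|_{pu^{-s}})u^s\) in \eqref{eq:difference} equals \(\mu_x|_p\) up to a negligible measure. The scalar coefficients sum to zero, since they form a \(D\)th difference of a polynomial of lower degree. So \(\tilde\nu|_p\) is negligible. Thus at most \(DA^{11}=A^{16}\) of the \(K\)-pieces of \(\tilde\nu\) are not negligible. By \cref{lem:cutoff}(ii) and \eqref{eq:degrees}, all \(K\)-pieces of \(\tilde\nu\) have order at least \(\theta_j-2\delta\).

    The same holds for \(\nu\). Otherwise, since \(\nu\) has finite support and \(u\) has infinite order in \(G_K\), we could choose \(p\) such that \(\nu|_p\) has order less than \(\theta_j-2\delta\) while no \(\nu|_{pu^s}\) with \(s\geq1\) does. In \eqref{eq:difference} at the point \(pu^D\), exactly one term would then have order less than \(\theta_j-2\delta\), and so would the sum.

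    Hence \(\ord(\mu_x|_p)\geq\theta_j-2\delta\) for all \(p\in C\) with \(\varphi(p)\neq0\), and \ref{C:inside} completes the proof.
\end{proof}

\begin{proof}[Proof of \cref{prop:localisation}]
    Fix a fibre \(P\) and a generator \(x\), and consider the points \(p\in P\) with \(\ord(\mu_x|_p)<\theta_j-2\delta\). By \cref{lem:rich}, they lie on at most \(2A^2\) curves contained in \(P\). Each of these curves either lies in a single coset of \(\gamma_J\), or is transversal and contains at most \(A^{11}\) of the points by \cref{lem:transversal}. Therefore at most \(2A^{13}\) of the \(J\)-pieces of \(\mu_x|_P\) have order less than \(\theta_j-2\delta\).

    Since \(\ord(\mu_x|_P)\geq\theta_j\), \cref{lem:cutoff}(ii) and \eqref{eq:degrees} show that every \(J\)-piece of \(\mu_x|_P\) has order at least
    \[
        \theta_j-2\delta-2A^{13}J\geq\theta_j-3\delta .
    \]
    As \(P\) and \(x\) were arbitrary, we conclude that \(\theta_{qj}\geq\theta_j-3n/q\).
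\end{proof}

\appendix

\section{Branch points in graphs without short cycles}
\label{app:branch}

Much sharper forms of \cref{lem:branch} are known, see \cite{BS02}. The version we need has a short proof.

Let the graph have \(V\) vertices and \(E\) edges. Since all degrees are at least two, \(V\leq E\leq Mg\). This proves the lemma if \(g\leq100\). Otherwise, put \(r:=\lfloor g/10\rfloor\) and choose a maximal set of vertices with pairwise distances greater than \(2r\). The balls of radius \(r\) around them are disjoint. Each ball contains at least \(r+1\geq g/10\) vertices, because a path without backtracking can always be continued and cannot return to a vertex in fewer than \(g\) steps. So we have chosen at most \(10M\) vertices.

By maximality, breadth-first search from the chosen vertices gives a spanning forest of at most \(10M\) trees of depth at most \(2r\). An edge outside the forest with both ends in one tree would create a cycle of length at most \(4r+1<g\). Two edges between the same pair of trees would create a cycle of length at most \(8r+2<g\). Hence at most \(50M^2\) edges lie outside the forest, and
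\[
    \sum_v(\deg v-2)=2(E-V)\leq100M^2 .
\]
All summands are non-negative, and each vertex of degree greater than two contributes at least one. This proves \cref{lem:branch}.

\end{document}
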